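\documentclass{elsart}
\usepackage{amsmath,amssymb}

\begin{document}

\begin{frontmatter}
\title{On Effective Simultaneous Approximation to the Logarithms and Roots of Consecutive Integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Let $f(n)$ be $\log n$, or $n^\theta$ with $\theta\in(0,1)$ rational. We show that
$\max_{n\le y}\|qf(n)\|\ge y^{-C}q^{-C(\log y)/\sqrt y}$ for all $y\ge C$ and all integers
$q\ge1$, where $C$ is computable and depends only on $f$. We also obtain an asymptotic formula
for the number of $y$-smooth integers in intervals near $x$ of length
$x(\log x)^{-\sqrt y/(C\log y)}$, uniformly for $C\le y\le(\log x)^{1/C}$.
\end{abstract}
\end{frontmatter}

\section{Introduction}

Fix a rational number $\theta\in[0,1)$, and put $f(n)=n^\theta$ if $\theta>0$, and
$f(n)=\log n$ if $\theta=0$. How close to integers can the numbers $qf(1),\dots,qf(y)$ all be,
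when $q$ is a positive integer? More precisely, if $\|\cdot\|$ is the distance to the nearest
integer, for which exponents $\kappa$ can one \emph{compute} a $c>0$ such that
\begin{equation}\label{question}
\max_{n\le y}\|qf(n)\|\ \ge\ cq^{-\kappa}\qquad\text{for all } q\ge1?
\end{equation}

Let $r+1$ be the dimension of the rational span of $1,f(1),\dots,f(y)$. Thus $r=\pi(y)$ for
logarithms, and $r\sim 6y/\pi^2$ for square roots. Dirichlet's theorem shows that
$\kappa\ge1/r$. For square roots it is easy to find admissible exponents that tend to $0$.
If the product of the first $J$ primes is at most $y$, then the square roots of its divisors form
a basis of a real field of degree $2^J$. Taking norms and applying transference (see
\cite[Ch.~V]{cassels}) gives (\ref{question}) with $\kappa=1/(2^J-1)$, which for the largest such
$J$ is
$$
\kappa=y^{-(\log 2+o(1))/\log\log y}.
$$

It is harder to make $\kappa$ as small as a fixed negative power of $y$, especially for
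logarithms, where there is no norm to take. Every $\kappa>1/r$ is admissible if one does not
ask for the value of $c$. This is Schmidt's theorem \cite{schmidt} when $\theta>0$, and for
logarithms it was recently proved by Chudnovsky \cite{chud}, building on \cite{openai,ljz}.
Both proofs are ineffective. Pad\'e approximants give effective results for the logarithms or
roots of $J$ numbers $1+j/N$; see Baker \cite{baker}, Rhin and Toffin \cite{rhin},
Osgood \cite{osgood}, Rickert \cite{rickert} and Bennett \cite{bennett}. There, however, $N$ has
to be at least exponentially large in $J$, so these results lead to no exponent of smaller
order than $1/\log y$.

We prove that a negative power of $y$ can be reached effectively. As far as we know, this is new
for every $\theta$. The constant $c$ is also only polynomially small in $y$.

\begin{thm}\label{main}
There is an effectively computable $C>0$, depending only on $\theta$, such that for all integers
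$y\ge C$ and $q\ge1$,
$$
\max_{n\le y}\|qf(n)\|\ \ge\ y^{-C}\,q^{-C(\log y)/\sqrt y}.
$$
\end{thm}

The case of logarithms is closely tied to the gaps between $y$-smooth numbers, that is, integers
with no prime factor exceeding $y$. Let $\Psi(x,y)$ count those up to $x$. Tijdeman
\cite{tijdeman} proved that for $y\ge3$ the gaps near $x$ are $\ll x/(\log x)^{\gamma}$, with a
small effective $\gamma>0$; explicit constants are given in \cite{llmt}. For fixed $y$, the result
of \cite{chud} and transference give an exponent of order $\pi(y)$, but only beyond a point which
that method does not determine. They therefore give nothing for a prescribed function
$y(x)\to\infty$. Among uniform results, the formula of Ennola \cite{ennola} for $\Psi(x,y)$ has
too large an error term to detect short intervals, and the short interval estimate of
Hildebrand and Tenenbaum \cite{ht} needs relative length at least
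$\exp(-(\log y)^{3/2-\epsilon})$. Our method gives the following.

\begin{thm}\label{smooth}
There is an effectively computable absolute constant $C>0$ such that, if
$$
C\le y\le(\log x)^{1/C}\qquad\text{and}\qquad(\log x)^{-\sqrt y/(C\log y)}\le\delta\le1,
$$
then, with $r=\pi(y)$ and an effective absolute implied constant,
$$
\Psi(xe^{\delta},y)-\Psi(x,y)=\bigl(1+O((\log x)^{-1/3})\bigr)\,
\frac{\delta\,(\log x)^{r-1}}{(r-1)!\,\prod_{p\le y}\log p}.
$$
\end{thm}

In particular, Tijdeman's theorem holds effectively with $\gamma\gg\sqrt y/\log y$. For
comparison, the Riemann Hypothesis, of which a proof has recently been announced (see
\cite[\S6.2]{guo}), yields cancellation in $\sum_{p\le y}p^{it}$ for $\log|t|$ up to about
$\sqrt y$. This corresponds to $\delta=\exp(-O(\sqrt y))$, and Theorem \ref{smooth} goes beyond
that range whenever $\log y=o(\log\log x)$.
\bigskip

\noindent{\bf Remark:} We do not make the exponent $1/r+\epsilon$ itself effective. Our exponent is
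$r^{-1/2+o(1)}$. The square root enters in Lemma \ref{pigeon}, where there are $Lh^2$ binary
digits to choose, and making the auxiliary function as small as $2^{-N}$ uses up about $N^2$ of them.
\bigskip

Both theorems come from linear forms in $1,f(1),\dots,f(y)$ which have small integer
coefficients and take a value of any prescribed small size. The pigeonhole principle supplies a
function
$$
R(z)=\sum_{j,\nu}c_{j\nu}(z+j)^{\theta-\nu}
$$
which is extremely small far out on the positive real axis. This resembles Fischler's use of
Siegel's lemma in his work on odd zeta values \cite{fischler}. The difficulty is that the
pigeonhole principle gives no lower bound at any given point. We therefore move towards the
singularities of $R$, and stop the first time that $|R|$ reaches the size we want. A harmonic
measure estimate, related to those of Borwein, Erd\'elyi and K\'os \cite{bek} for polynomials with
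bounded coefficients, shows that $R$ is not much larger in a disc about this point. Integrating
$R$ there against a polynomial, as in the classical treatment of logarithms \cite{alladi}, then
gives the linear form.

Two-sided bounds for linear forms are used here as in Nesterenko's criterion \cite{nesterenko}.
For Theorem \ref{smooth} we also use a device found in Croot \cite{croot}: once there are smooth
rationals at every scale of distance from $1$, a greedy product of them approximates any
given number.
\bigskip

\section{Proofs of Theorems \ref{main} and \ref{smooth}.}

From now on $y$ is a sufficiently large integer; rounding $y$ down in Theorem \ref{smooth}
affects only the value of $C$. All constants, including those implied by $O$ and by
``sufficiently large'', are effective and depend only on $\theta$. By a \emph{form of height at most}
$H$ we mean an expression
$$
\Lambda=a_0+\sum_{n=1}^{y}a_nf(n),\qquad a_n\in\mathbb Z,\quad |a_n|\le H\quad(0\le n\le y).
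$$
For a real vector $v=(v_p)_{p\le y}$ indexed by the primes, put $\ell(v)=\sum_{p\le y}v_p\log p$.

We deduce the theorems from two propositions.

\begin{prop}\label{prop1}
There is a constant $C_1\ge1$ with the following property. For every integer $h\ge1$ and every real
$\xi$ with $\exp(-h\sqrt y/40)\le\xi\le1$, there is a form $\Lambda$ of height at most $y^{C_1h}$ such that
$$
\xi/2<\Lambda\le\xi.
$$
\end{prop}

\begin{prop}\label{prop2}
There is an absolute constant $C_2\ge1$ with the following property. For every integer $h\ge1$ and
every $v\in\mathbb R^{\pi(y)}$, there is an $a\in\mathbb Z^{\pi(y)}$ such that
$$
\max_{p\le y}|v_p-a_p|\le y^{C_2h}\qquad\text{and}\qquad|\ell(v-a)|\le\exp(-h\sqrt y/80).
$$
\end{prop}

To prove Theorem \ref{main}, apply Proposition \ref{prop1} with $\xi=1/(2q)$ and
$$
h=\left\lceil\frac{40\log(2q)}{\sqrt y}\right\rceil\le 2+\frac{40\log q}{\sqrt y}.
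$$
Then $1/4<q\Lambda\le1/2$, and so
$$
\frac14<\|q\Lambda\|\le y^{1+C_1h}\max_{n\le y}\|qf(n)\|.
$$
Since $y^{C_1h}\le y^{2C_1}q^{40C_1(\log y)/\sqrt y}$, the theorem follows. \qed
\bigskip

To prove Theorem \ref{smooth}, take $C\ge640C_2$ sufficiently large, and put
$$
u=\log x,\qquad h=\left\lfloor\frac{\log u}{2C_2\log y}\right\rfloor,\qquad
K=y^{C_2h},\qquad \varepsilon=\exp(-h\sqrt y/80).
$$
As $u\ge y^C$, we have $h\ge1$, and hence $h\ge(\log u)/(4C_2\log y)$. Therefore
$\varepsilon\le u^{-\sqrt y/(320C_2\log y)}\le\delta^2$. Also $K\le\sqrt u$. It follows that
\begin{equation}\label{errors}
\varepsilon/\delta\le\sqrt\varepsilon\le u^{-1}\qquad\text{and}\qquad Ky^2/u\le u^{-1/3}.
\end{equation}

By Proposition \ref{prop2}, the integer translates of the compact set
$$
\{v\in\mathbb R^r\ :\ \max_p|v_p|\le K,\ |\ell(v)|\le\varepsilon\}
$$
cover $\mathbb R^r$. This set thus contains a measurable fundamental domain $\mathcal D$ for
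$\mathbb Z^r$. The integers to be counted correspond to the elements of
$$
\mathcal N=\{a\in\mathbb Z^r\ :\ \min_p a_p\ge0,\ u<\ell(a)\le u+\delta\},
$$
and $|\mathcal N|$ is the volume of $\mathcal N+\mathcal D$. Write
$$
S(b,T_1,T_2)=\{v\in\mathbb R^r\ :\ \min_p v_p\ge b,\ T_1<\ell(v)\le T_2\}.
$$
Then
\begin{equation}\label{sandwich}
S(K,u+\varepsilon,u+\delta-\varepsilon)\ \subseteq\ \mathcal N+\mathcal D\ \subseteq\
S(-K,u-\varepsilon,u+\delta+\varepsilon).
\end{equation}
Let $\vartheta=\sum_{p\le y}\log p\le y\log4$ and $\Pi=\prod_{p\le y}\log p$. Each of the two
outer sets in (\ref{sandwich}) is a difference of simplices. By the mean value theorem, its volume is
$$
\frac{(T_2-b\vartheta)^r-(T_1-b\vartheta)^r}{r!\,\Pi}
=(\delta+O(\varepsilon))\,\frac{(u+O(Ky))^{r-1}}{(r-1)!\,\Pi}.
$$
By (\ref{errors}) and the bound $r\le y$, this equals
$(1+O(u^{-1/3}))\,\delta u^{r-1}/((r-1)!\,\Pi)$, as required. \qed
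\bigskip

\section{Proof of Proposition \ref{prop1}.}

Let $k$ be the denominator of $\theta$, with $k=1$ if $\theta=0$. For positive integers $L$ and
$h$, let $\mathcal F(L,h)$ be the set of functions
\begin{equation}\label{Rdef}
R(z)=\sum_{j=0}^{L-1}\sum_{\nu=3}^{h+2}c_{j\nu}(z+j)^{\theta-\nu},
\qquad c_{j\nu}\in\mathbb Z,\quad|c_{j\nu}|\le2^h,
\end{equation}
in which $c_{0\nu}\ne0$ for some $\nu$. We use principal branches. Each such $R$ is holomorphic
off $(-\infty,0]$, is real on $(0,\infty)$, and tends to $0$ at $+\infty$. Put
$$
E=e^{3000k},\qquad A=\lceil\log_2(288E^3)\rceil.
$$

We use four lemmas, whose proofs are given in Section \ref{lemmas}. The first constructs $R$, and
the second describes $R$ near the last point where it has a given size.

\begin{lem}\label{pigeon}
If $L$ is sufficiently large, then for every $h\ge1$ there is an $R\in\mathcal F(L,h)$ such that
$|R(z)|\le2^{-h\sqrt L/7}$ for all real $z\ge5L$.
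\end{lem}

\begin{lem}\label{crossing}
Let $R\in\mathcal F(L,h)$ and $0<\eta\le E^{-h}$. Let $s$ be the least real number $s\ge4$ such that
$|R|\le\eta$ on $[s,\infty)$. Then $s>100$, $|R(s)|=\eta$, and
$$
|R(z)|\le E^h\eta\qquad\text{for all complex $z$ with }|z-s|\le8.
$$
\end{lem}

The other two lemmas turn this information into a form.

\begin{lem}\label{moment}
Let $g$ be holomorphic on $|v|\le6$, and real for real $v$. Suppose that $|g|\le E^h$ on this disc,
and that $|g(v_0)|=1$ for some $v_0\in[1,2]$. Put
$$
I_\mu=\int_0^3g(v)\,v^{h+1+\mu}(3-v)^{h+1}\,dv.
$$
Then there is an integer $0\le\mu<Ah$ with $E^{-2h}/10\le|I_\mu|\le(18\cdot3^AE)^h$.
\end{lem}

\begin{lem}\label{arithmetic}
Let $R\in\mathcal F(L,h)$, and let $m\ge1$ and $\mu\ge0$ be integers with $m+L+2\le y$. Put
$D=2h+2+\mu$ and $\Delta={\rm lcm}(1,2,\dots,kD)$. Then
$$
\Delta\int_m^{m+3}R(z)\,(z-m)^{h+1+\mu}(m+3-z)^{h+1}\,dz
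$$
is a form of height at most $y^{O(D)}$.
\end{lem}

Now let $h$ and $\xi$ be as in the Proposition, and set
$$
L=\lfloor y/7\rfloor,\qquad B=18\cdot3^AE\cdot4^{k(A+4)},\qquad\eta=\xi B^{-h}.
$$
Then $\eta\le E^{-h}$. Since $y$ is large and $(\log2)/(7\sqrt7)>1/30$, we also have
$$
\eta\ge\exp(-h\sqrt y/30)\ge2^{-h\sqrt L/7}.
$$
Take $R$ from Lemma \ref{pigeon} and $s$ from Lemma \ref{crossing}. Then $100<s\le5L$.

Let $m=\lfloor s\rfloor-1$ and $g(v)=R(m+v)/\eta$. We have $s-m\in[1,2)$, so $|v|\le6$ implies
$|m+v-s|\le8$. By Lemma \ref{crossing}, the function $g$ satisfies the hypotheses of Lemma
\ref{moment} with $v_0=s-m$. Let $\mu$ be the integer which that lemma provides.

Since $m+L+2\le6L+1\le y$, Lemma \ref{arithmetic} applies, with $D\le(A+4)h$. It shows that
$\Lambda_0=\Delta\eta I_\mu$ is a form of height at most $y^{O(h)}$. From
$1\le\Delta\le4^{kD}$ and the bounds for $I_\mu$ we get
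$$
\frac{\xi}{10(BE^2)^h}\le|\Lambda_0|\le\xi.
$$
Finally, put $\Lambda=\lfloor\xi/|\Lambda_0|\rfloor\,|\Lambda_0|$. Then $\xi/2<\Lambda\le\xi$. The
integer multiplier is at most $10(BE^2)^h$, so $\Lambda$ is again a form of height at most
$y^{O(h)}$. \qed
\bigskip

\section{Proof of Proposition \ref{prop2}.}

In this section $\theta=0$. Put $H=y^{C_1h}$ and $\varepsilon=\exp(-h\sqrt y/80)$. We first remove
the constant term from our forms. We claim that for every $\xi\in[\varepsilon,1]$ there is a
$b\in\mathbb Z^{\pi(y)}$ with
\begin{equation}\label{step}
\xi/2<\ell(b)\le\xi\qquad\text{and}\qquad\max_p|b_p|\le32yH^4.
\end{equation}

As $y$ is large, $8H^2\le1/\varepsilon$, and so $\xi/(8H^2)\ge\varepsilon^2=\exp(-h\sqrt y/40)$.
Proposition \ref{prop1} thus gives forms $\Lambda_1,\Lambda_2$ of height at most $H$ with
$$
\frac{\xi}{4H}<\Lambda_1\le\frac{\xi}{2H},\qquad\frac{\xi}{16H^2}<\Lambda_2\le\frac{\xi}{8H^2}.
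$$
Let $d_1,d_2$ be their constant terms. Put $\Lambda=\Lambda_2$ if $d_2=0$, and
$\Lambda=d_2\Lambda_1-d_1\Lambda_2$ otherwise. In the second case,
$$
\frac{\xi}{4H}<|d_2\Lambda_1|\le\frac\xi2\qquad\text{and}\qquad|d_1\Lambda_2|\le\frac{\xi}{8H}.
$$
So in both cases $\Lambda$ has constant term $0$ and height at most $2H^2$, and
$\xi/(16H^2)<|\Lambda|\le\xi$. Multiplying by an integer of absolute value at most $16H^2$, we move
its value into $(\xi/2,\xi]$. Now express each $\log n$ in terms of logarithms of primes. Since
the exponent of any prime in $y!$ is at most $y$, we obtain (\ref{step}).

Given $v$, start with $a_p=\lfloor v_p\rfloor$ for odd $p$, and choose the integer $a_2$ so that
$0\le\ell(v-a)<\log2$. Then $|v_2-a_2|\log2\le\sum_{p\le y}\log p$, so every coordinate of
$v-a$ is at most $2y$ in absolute value.

As long as $\ell(v-a)>\varepsilon$, take $b$ from (\ref{step}) with $\xi=\ell(v-a)$, and replace
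$a$ by $a+b$. This keeps $\ell(v-a)$ non-negative, and reduces it to less than half its previous
value. The process therefore stops after at most $hy$ steps. At that point
$0\le\ell(v-a)\le\varepsilon$, and
$$
\max_p|v_p-a_p|\le2y+32hy^2H^4\le y^{(4C_1+4)h}.
$$
We may take $C_2=4C_1+4$. \qed
\bigskip

\section{Proofs of Lemmas.}\label{lemmas}

\begin{pf*}{PROOF of Lemma \ref{pigeon}.}
Given any integers $c_{j\nu}$ with $|c_{j\nu}|\le2^h$, define $R$ by (\ref{Rdef}), and put
$$
F(\zeta)=\sum_{j,\nu}c_{j\nu}\Bigl(\frac{\zeta}{2L}\Bigr)^{\nu-3}
\Bigl(1+\frac{j\zeta}{2L}\Bigr)^{\theta-\nu}.
$$
Then $R(z)=z^{\theta-3}F(2L/z)$ for real $z\ge2L$. On $|\zeta|\le1$ the function $F$ is
holomorphic, and
$$
|F(\zeta)|\le Lh\,2^h\,2^{h+2}\le G,\qquad\text{where }G=4L\cdot8^h.
$$
Its Taylor coefficients $F_0,F_1,\dots$ at $0$ are real and depend linearly on the $c_{j\nu}$. By
Cauchy's estimate they lie in $[-G,G]$.

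Let $N=\lfloor h\sqrt L/3\rfloor$. If $L$ is large, then for all $h\ge1$,
\begin{equation}\label{Nsize}
4G\le2^{h\sqrt L/7}\le2^{N/2}.
\end{equation}
Cut $[-G,G]$ into $4^N$ equal intervals, each of which then has length at most $2^{-N}$. The vector
$(F_0,\dots,F_{N-1})$ lies in one of $2^{2N^2}$ boxes. There are $2^{Lh^2}>2^{2N^2}$ arrays with
$0\le c_{j\nu}<2^h$, so two of them give the same box.

The difference of these two arrays is a non-zero array with $|c_{j\nu}|\le2^h$, for which
$|F_n|\le2^{-N}$ whenever $n<N$. For real $z\ge4L$ we have $2L/z\le1/2$, and so by (\ref{Nsize}),
$$
|R(z)|\le|F(2L/z)|\le2\cdot2^{-N}+2G\cdot2^{-N}\le2^{-N/2}\le2^{-h\sqrt L/7}.
$$
Let $j_0<L$ be the least $j$ for which some $c_{j\nu}$ is non-zero. Then $R(z-j_0)$ belongs to
$\mathcal F(L,h)$, and satisfies the same bound for $z\ge5L$. \qed
\end{pf*}

\begin{pf*}{PROOF of Lemma \ref{crossing}.}
We begin with an upper bound. Suppose that $z$ is a complex number with $|z+j|\ge1/16$ for all
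integers $j\ge0$. At most two such $j$ have $|{\rm Re}\,z+j|<1$, so
$$
\sum_{j\ge0}|z+j|^{-2}\le2\cdot256+2\sum_{n\ge1}n^{-2}<516.
$$
Since $-h\le\theta+2-\nu<0$, it follows that
\begin{equation}\label{upper}
\sum_{j,\nu}|c_{j\nu}|\,|z+j|^{\theta-\nu}\le516\,h\,2^h16^h\le M,\qquad\text{where }M=e^{10h}.
\end{equation}
Note that $M$ does not depend on $L$. Let
$$
\Omega=\{z\in\mathbb C\setminus(-\infty,0]\ :\ {\rm Re}\sqrt z\ge1/4\}.
$$
For $z\in\Omega$, both factors in $z+j=(\sqrt z+i\sqrt j)(\sqrt z-i\sqrt j)$ have real part at least
$1/4$. Hence (\ref{upper}) applies, and $|R|\le M$ on $\Omega$.

Next we find a point of $\Omega$ at which $R$ is not too small. Consider
$$
\Phi(w)=\sum_\nu c_{0\nu}w^{k(\theta-\nu)}+\sum_{j\ge1}\sum_\nu c_{j\nu}(w^k+j)^{\theta-\nu}.
$$
The exponents $k(\theta-\nu)$ are distinct negative integers. So $\Phi$ is holomorphic in $|w|<1$,
apart from a pole at $0$ whose leading coefficient is a non-zero integer. By Jensen's formula, the
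mean of $\log|\Phi|$ on the circle $|w|^k=1/2$ is non-negative. By (\ref{upper}), we have
$|\Phi|\le M$ on this circle. The arc $|\arg w|\le\pi/(2k)$ makes up a proportion $1/(2k)$ of the
circle, and on it $\Phi(w)=R(w^k)$. Hence there is a $z_0$ with
\begin{equation}\label{lower}
|z_0|=1/2,\qquad{\rm Re}\,z_0\ge0,\qquad|R(z_0)|\ge M^{-2k}.
\end{equation}
In particular, ${\rm Re}\sqrt{z_0}\ge1/2$.

Now put $\sigma=\sqrt s-1/4>1$ and $\lambda=\log(M/\eta)>0$. The function
$$
\tau=\tau(z)=\frac{\sqrt z-1/4}{\sigma}
$$
maps $\Omega$ onto the closed right half-plane, and $[s,\infty)$ onto $[1,\infty)$. Write
$\tau=\sin(\alpha+i\beta)$, with $0\le\alpha\le\pi/2$ and $\beta$ real. As a function of $z$,
$\alpha$ is continuous on $\Omega$, and harmonic in the interior of $\Omega\setminus[s,\infty)$. It
equals $0$ on the boundary of $\Omega$, and $\pi/2$ on $[s,\infty)$.

Thus $\log|R|-\log M+2\alpha\lambda/\pi$ is subharmonic and bounded above in this slit region, and
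is at most $0$ at all its finite boundary points. The extended maximum principle gives
\begin{equation}\label{two}
|R(z)|\le Me^{-2\alpha\lambda/\pi}=\eta\,e^{(1-2\alpha/\pi)\lambda}\qquad(z\in\Omega).
\end{equation}

We apply (\ref{two}) twice. At $z=z_0$ we have $|\tau|\le1$, so $\cosh^2\beta\le1+|\tau|^2\le2$, and
$$
\frac1{4\sigma}\le{\rm Re}\,\tau=\sin\alpha\cosh\beta\le\sqrt2\,\alpha.
$$
Hence $2\alpha/\pi\ge1/(9\sigma)$ at $z_0$. Comparing (\ref{two}) with (\ref{lower}), we find that
\begin{equation}\label{far}
\lambda\le9\sigma(2k+1)\log M\le270\,k\sigma h.
\end{equation}
On the other hand, $\lambda\ge\log(1/\eta)\ge3000kh$. Therefore $\sigma>11$ and $s>100$. As $s>4$,
the minimality of $s$ and the continuity of $R$ imply that $|R(s)|=\eta$.

Finally, let $|z-s|\le8$. Then $z\in\Omega$, and
$$
|1-\tau|=\frac{|z-s|}{\sigma\,|\sqrt z+\sqrt s|}\le\frac8{\sigma^2}.
$$
Using the inequality $1-\cos t\ge(2t/\pi)^2$ for $0\le t\le\pi/2$, we also have
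$$
|1-\tau|=\cosh\beta-\sin\alpha\ge1-\sin\alpha\ge(1-2\alpha/\pi)^2.
$$
So $1-2\alpha/\pi\le3/\sigma$. By (\ref{two}) and (\ref{far}),
$$
|R(z)|\le\eta\,e^{3\lambda/\sigma}\le\eta\,e^{810kh}\le E^h\eta.\qquad\qed
$$
\end{pf*}

\begin{pf*}{PROOF of Lemma \ref{moment}.}
Let $W(v)=(v(3-v))^{h+1}$. Then $0\le W\le6^h$ on $[0,3]$, which gives the upper bound for every
$\mu<Ah$. Also $W\ge1$ on $[1/2,5/2]$. By Cauchy's estimate, $|g'|\le E^h$ on $[0,3]$, so
$|g(v)|\ge1/2$ for real $v$ with $|v-v_0|\le E^{-h}/2$. Since $g$ is real on $[0,3]$,
\begin{equation}\label{energy}
\int_0^3g(v)^2W(v)\,dv\ge\frac{E^{-h}}4.
\end{equation}

Write $g(v)=\sum_{\mu\ge0}g_\mu v^\mu$, so that $|g_\mu|\le E^h6^{-\mu}$. The integral in
(\ref{energy}) equals $\sum_\mu g_\mu I_\mu$. As $|I_\mu|\le3E^h3^\mu6^h$ and $2^A\ge288E^3$,
$$
\sum_{\mu\ge Ah}|g_\mu I_\mu|\le6\cdot6^hE^{2h}2^{-Ah}\le\frac{E^{-h}}8.
$$
Therefore
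$$
\frac{E^{-h}}8\le\sum_{\mu<Ah}|g_\mu I_\mu|\le\frac65E^h\max_{\mu<Ah}|I_\mu|,
$$
which gives the lower bound. \qed
\end{pf*}

\begin{pf*}{PROOF of Lemma \ref{arithmetic}.}
Consider one term $(z+j)^{\theta-\nu}$ of $R$. Put $t=z+j$, $U=m+j$ and $V=U+3$, so that
$1\le U<V\le y$. The polynomial in the integrand becomes
$$
(t-U)^{h+1+\mu}(V-t)^{h+1}=\sum_{n=0}^Dw_nt^n,\qquad w_n\in\mathbb Z,\quad|w_n|\le(2y)^D.
$$
It is divisible in $\mathbb Z[t]$ by $(t-U)^{h+1}$, so $U^{h+1-n}$ divides $w_n$ for $n\le h+1$. The
same holds with $V$ in place of $U$. Since $\nu-1\le h+1$, the numbers
$$
X_n=w_nV^{n-\nu+1},\qquad Y_n=w_nU^{n-\nu+1}
$$
are integers for every $n$, and their absolute values are at most $(2y^2)^D$.

If $\theta=0$ and $n=\nu-1$, then $\int_U^Vw_nt^{n+\theta-\nu}\,dt=w_n(\log V-\log U)$. In every
other case,
$$
\int_U^Vw_nt^{n+\theta-\nu}\,dt=\frac{k\,(X_nV^\theta-Y_nU^\theta)}{k(n-\nu+1+\theta)}.
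$$
The denominator here is a non-zero integer of absolute value at most $kD$, so it divides $\Delta$.
As $\Delta\le4^{kD}$, each of these integrals becomes a form of height at most $y^{O(D)}$ after
multiplication by $\Delta$. The expression in the Lemma is a sum of $Lh(D+1)$ such forms, each
multiplied by an integer of absolute value at most $2^h$. Its height is therefore at most
$y^{O(D)}$. \qed
\end{pf*}

\end{document}
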